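\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\BLO}{\mathrm{BLO}}
\newcommand{\OSC}{\mathrm{OSC}}
\newcommand{\LOSC}{\mathrm{LOSC}}
\newcommand{\INF}{\mathrm{INF}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\title[The John--Nirenberg inequality on balls]{The John--Nirenberg inequality on Euclidean balls of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

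\begin{document}

\begin{abstract}
We prove that the John--Nirenberg inequality for Euclidean balls of $\R^d$ does not hold with constants independent of $d$, and we find the exact rate of its failure. For every fixed $A>1$ the best constant $K$ in
\[
|\{x\in B:\,|f(x)-f_B|>\lambda\}|\le A|B|\exp\left(-\frac{\lambda}{K\|f\|_{\BMO}}\right)
\]
equals $(\sigma^{-1}+o(1))\log d/\log\log d$. Here $\sigma$ is the supremum of the mean oscillations of $\log|x|$ over all Gaussian measures on the line. This follows from a cutoff at the level $\sigma^{-1}\log d$: below it Chebyshev's inequality is optimal up to a constant, and above it the decay is exponential uniformly in $d$. We also find the sharp dimensional growth in the John--Str\"omberg theorem. For $\BLO$, in contrast, the corresponding inequalities are dimension-free.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{$\BMO$ and the John--Nirenberg inequality}
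In this paper a ball is an open Euclidean ball of $\R^d$, $d\ge2$. We write $\mu_B$ for the normalized Lebesgue measure on a ball $B$ and $f_B=\int f\,d\mu_B$. For $1\le p<\infty$ put
\[
\|f\|_{\BMO^p}=\sup_B\left(\int|f-f_B|^pd\mu_B\right)^{1/p},\qquad \|f\|_{\BMO}=\|f\|_{\BMO^1}.
\]
By the theorem of John and Nirenberg \cite{JN}, in each dimension there are $A$ and $K$ such that
\begin{equation}\label{JN}
\mu_B\{|f-f_B|>\lambda\}\le A\exp\left(-\frac{\lambda}{K\|f\|_{\BMO^p}}\right),\qquad\lambda>0,
\end{equation}
for all $f$ and $B$. The same is true with cubes in place of balls. On the line the best constants for $p=1$ were found by Korenovskii \cite{Kor} and Lerner \cite{Ler}.

It is a well-known problem whether $A$ and $K$ can both be chosen independent of $d$. Balls and cubes give separate problems, since the usual comparison of the two norms depends on $d$. For cubes Wik \cite{Wik} obtained $K=O(\sqrt d)$ with an absolute $A$. Cwikel, Sagher and Shvartsman \cite{CSS,Cw} showed that a positive answer to a certain geometric question would give absolute constants. Dafni and Gibara \cite{DG} raised the issue for general families of shapes. The work closest to ours is that of Slavin and Zatitskii \cite{SZ}. They proved dimension-free estimates for the $\BMO$ norm defined by the heat kernel. Comparing that norm with the norm over balls, they deduced exponential integrability on balls with $K=O(\sqrt d)$.

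We settle the problem for balls in the negative. Let $N$ be a standard normal variable and set
\begin{equation}\label{sigma}
\sigma_p=\sup_{a\in\R}\Big(\E\big|\log|N+a|-\E\log|N+a|\big|^p\Big)^{1/p}\in(0,\infty).
\end{equation}
Denote by $K_{d,p}(A)$ the infimum of the numbers $K$ for which \eqref{JN} holds on $\R^d$. Our main result, Theorem \ref{T2}, has the following consequence.

\begin{theorem}\label{T1}
For every $1\le p<\infty$ and $A>1$,
\[
K_{d,p}(A)=\left(\frac1{p\,\sigma_p}+o(1)\right)\frac{\log d}{\log\log d},\qquad d\to\infty.
\]
\end{theorem}

\subsection{Definition of local oscillations}
We use two functionals from Karagulyan's paper \cite{Kar}. The first goes back to John \cite{John} and Str\"omberg \cite{Str}, and we need it for general measures.

\begin{definition}
Let $\mu$ be a probability measure and $1/2<\alpha<1$. Then $\OSC_{\mu,\alpha}(f)$ is the infimum of the lengths of closed intervals $J$ with $\mu\{f\in J\}>\alpha$. We put $\|f\|_{\BMO_\alpha}=\sup_B\OSC_{\mu_B,\alpha}(f)$.
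\end{definition}

\begin{definition}
Suppose that $\INF_B(f)=\operatorname{ess\,inf}_Bf$ is finite for each ball $B$. Then $\LOSC_{B,\alpha}(f)$ is the infimum of the numbers $b$ with $\mu_B\{f\le\INF_B(f)+b\}>\alpha$. We put
\[
\|f\|_{\BLO_\alpha}=\sup_B\LOSC_{B,\alpha}(f),\qquad\|f\|_{\BLO}=\sup_B\big(f_B-\INF_B(f)\big).
\]
\end{definition}

The class $\BLO$ is due to Coifman and Rochberg \cite{CR}. The definitions and Chebyshev's inequality give $\|f\|_{\BMO_\alpha}\le\|f\|_{\BLO_\alpha}$ and
\begin{equation}\label{cheb}
\|f\|_{\BMO_\alpha}\le\frac{2\|f\|_{\BMO}}{1-\alpha},\qquad\|f\|_{\BLO_\alpha}\le\frac{\|f\|_{\BLO}}{1-\alpha}.
\end{equation}

\subsection{Notations}
Functions are real-valued and Borel, and logarithms are natural. The letters $c,C$ denote positive constants that may depend on $p,q,\alpha,\theta,\varepsilon,\eta$, but never on $d$, the function or the ball. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$.

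Throughout, $G$ is a standard Gaussian vector in $\R^d$, $U$ is uniformly distributed in the unit ball, and $\phi$ is the density of $N$. The law of $z+\sqrt t\,G$ is denoted by $\gamma_{z,t}$. For a function $f$, a random variable $\xi$ and probability measures $\mu,\nu$ we write
\begin{align*}
&u(z,t)=\int f\,d\gamma_{z,t}, &&\osc_p(\xi)=(\E|\xi-\E\xi|^p)^{1/p},\\
&\TV(\mu,\nu)=\sup_E|\mu(E)-\nu(E)|, &&\|\xi\|_{\exp}=\inf\{b>0:\,\E e^{|\xi|/b}\le2\}.
\end{align*}
Recall that $\|\cdot\|_{\exp}$ is a norm, and that $\|\xi\|_{\exp}\lesssim1$ is equivalent to a bound $\PP\{|\xi|>\lambda\}\le Ce^{-c\lambda}$.

\subsection{Main results}
Consider the extremal distribution function
\[
T_{d,p}(\lambda)=\sup\big\{\mu_B\{|f-f_B|>\lambda\}:\ B\subset\R^d,\ \|f\|_{\BMO^p}\le1\big\}.
\]
Chebyshev's inequality gives $T_{d,p}(\lambda)\le\lambda^{-p}$.

\begin{theorem}\label{T2}
Let $1\le p<\infty$ and $L=\sigma_p^{-1}\log d$. For every positive $\theta\ne1$ there are $c>0$ and $d_0$, depending only on $p$ and $\theta$, such that for $d\ge d_0$
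\begin{align}
&T_{d,p}(\lambda)\ge c\lambda^{-p}&&\text{if }\theta<1\text{ and }1\le\lambda\le\theta L,\label{lower}\\
&T_{d,p}(\lambda)\le e^{-c\lambda}&&\text{if }\theta>1\text{ and }\lambda\ge\theta L.\label{upper}
\end{align}
\end{theorem}

\begin{corollary}\label{C1}
For $1\le p<q<\infty$, the supremum of $\|f\|_{\BMO^q}/\|f\|_{\BMO^p}$ over non-constant $f\in\BMO(\R^d)$ is comparable to $(\log d)^{1-p/q}$.
\end{corollary}

In \cite[Theorems 1.3 and 1.4]{Kar} the identities $\BLO_\alpha=\BLO$ and $\BMO_\alpha=\BMO$ are derived from a single proposition. On balls of high dimension they behave differently.

\begin{theorem}\label{T3}
For $1/2<\alpha<1$, the supremum of $\|f\|_{\BMO}/\|f\|_{\BMO_\alpha}$ over non-constant $f\in\BMO_\alpha(\R^d)$ is comparable to $\log d$.
\end{theorem}

\begin{theorem}\label{T4}
For $1/2<\alpha<1$ there is $c>0$, depending only on $\alpha$, such that for every $f\in\BLO_\alpha(\R^d)$ and every ball $B$
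\[
\mu_B\{f-\INF_B(f)>\lambda\}\le2\exp\big(-c\lambda/\|f\|_{\BLO_\alpha}\big),\qquad\lambda>0.
\]
In particular, $\|f\|_{\BLO}\sim\|f\|_{\BLO_\alpha}$ uniformly in $d$.
\end{theorem}

\begin{remark}
Two steps in our upper bounds have analogues in \cite{Kar}. There the oscillation against a kernel is estimated by decomposing the kernel into normalized indicators of balls, at the cost of a logarithmic moment \cite[Lemma 4.4]{Kar}. A bound for $\alpha$-oscillations is turned into a halving inequality for level sets \cite[Proposition 5.1]{Kar}, a formulation that we follow. Both steps rely on doubling, and the doubling constant of $\R^d$ is $2^d$. In Section \ref{S3} we carry out the two steps for the Gaussian kernel without doubling. In Section \ref{S4} the logarithmic moment of a signed kernel produces the constant $\sigma_p$.
\end{remark}

\begin{remark}
The factor $A$ is fixed in Theorem \ref{T1}. If instead $K$ is fixed, then \eqref{lower} forces $A\ge d^{1/(K\sigma_p)-o(1)}$. Our examples also give $A_2$ weights with no dimension-free reverse H\"older inequality on balls (Corollary \ref{C2}). They use the curvature of the sphere, and we make no claim about cubes.
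\end{remark}

\begin{remark}
An exponential estimate for $\BLO$ over cubes in a fixed dimension is proved in \cite{WZT}. For the sharp constants on the line see \cite{Zh}.
\end{remark}

\section{Preliminary properties of balls in high dimension}\label{S2}

We need two standard facts (see \cite{Led}). If $F$ is $b$-Lipschitz, then
\begin{equation}\label{conc}
\E e^{\beta(F(G)-\E F(G))}\le e^{\beta^2b^2/2}\quad(\beta\in\R),\qquad\osc_2(F(G))\le b.
\end{equation}
Also $\big\||G|^2-d\big\|_{\exp}\lesssim\sqrt d$, and therefore $\big\||G|-\sqrt d\big\|_{\exp}\lesssim1$.

Put $Y=\sqrt d\,U_1$ and $V=d(1-|U|^2)$. Then
\begin{equation}\label{V}
\PP\{V>y\}=(1-y/d)_+^{d/2}\le e^{-y/2}\quad(y\ge0),\qquad\E V\le2,\qquad\E Y^2\le1.
\end{equation}
If $\omega_d$ is the volume of the unit ball, the density of $Y$ is
\[
\phi_d(y)=c_d(1-y^2/d)_+^{(d-1)/2},\qquad c_d=\frac{\omega_{d-1}}{\sqrt d\,\omega_d}\le\sqrt{\frac{d+1}{2\pi d}}\le1.
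\]
Hence $\phi_d(y)\le e^{-y^2/4}$, and $\phi_d\to\phi$ pointwise and in $L^1(\R)$. A line parallel to $z-z'$ meets $B(z,r)\setminus B(z',r)$ in a set of length at most $|z-z'|$. Since $c_d\le1$, it follows that
\begin{equation}\label{shift}
\TV(\mu_{B(z,r)},\mu_{B(z',r)})\le\sqrt d\,|z-z'|/r.
\end{equation}

The uniform measure on the unit sphere of $\R^{d+2}$ projects onto the uniform measure on the unit ball of $\R^d$ (see, e.g., \cite{BGMN}). So the Gaussian kernel is a mixture of concentric balls. Namely, if $R$ is independent of $U$ and distributed as the length of a standard Gaussian vector in $\R^{d+2}$, then
\begin{equation}\label{mix}
RU\text{ has the law }\gamma_{0,1}.
\end{equation}
We have
\begin{equation}\label{R}
\E(R-\sqrt d)^2\le\frac{\E(R^2-d)^2}{d}\le6,\qquad\E R^{-2}=\frac1d,\qquad\PP\{R\ge\sqrt d\}\ge c,
\end{equation}
the last bound by the central limit theorem.

\begin{lemma}\label{L1}
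Let $\Lambda_a(y)=\log|y+a|-\log(1+|a|)$. Then
\begin{equation}\label{log}
\sup_{a\in\R}\int_\R e^{|\Lambda_a(y)|/2}e^{-y^2/4}dy<\infty.
\end{equation}
Moreover, $\sigma_p<\infty$ and $\sup_a\osc_p(\log|Y+a|)\to\sigma_p$ as $d\to\infty$.
\end{lemma}

\begin{proof}
The inequalities $|y+a|\le(1+|y|)(1+|a|)$ and $1+|a|\le|y+a|+1+|y|$ give
\[
e^{|\Lambda_a(y)|/2}\le(1+|y|)^{1/2}+\left(1+\frac{1+|y|}{|y+a|}\right)^{1/2}.
\]
This proves \eqref{log} and the finiteness of $\sigma_p$. For any $F$,
\[
\left|\int F\cdot(\phi_d-\phi)\right|^2\le\|\phi_d-\phi\|_{L^1}\int F^2\cdot(\phi_d+\phi).
\]
Take $F=\Lambda_a$ and then $F=|\Lambda_a-\E\Lambda_a(N)|^p$. By \eqref{log} the right side tends to zero uniformly in $a$. Hence so does $\osc_p(\Lambda_a(Y))-\osc_p(\Lambda_a(N))$.
\end{proof}

The next lemma is known in the theory of stochastic orders \cite{SS}.

\begin{lemma}\label{L2}
If $S:\R\to\R$ is monotone and $1$-Lipschitz and $\xi\in L^p$, then $\osc_p(S(\xi))\le\osc_p(\xi)$.
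\end{lemma}

\begin{proof}
We may assume that $S$ is non-decreasing. Let $\xi_0=\xi-\E\xi$, $\zeta=S(\xi)-\E S(\xi)$, and let $D$ be the right derivative of $|x|^p$. By convexity, $|\xi_0|^p\ge|\zeta|^p+D(\zeta)(\xi_0-\zeta)$. Both factors in the last term are non-decreasing functions of $\xi$, and the second has mean zero. So the product has non-negative expectation.
\end{proof}

\section{Oscillations against the Gaussian kernel}\label{S3}

In this section $1/2<\alpha<1$, $\eta=(\alpha-1/2)/4$ and $\|f\|_{\BMO_\alpha}<1$. All constants depend on $\alpha$ only.

\begin{lemma}\label{L3}
There is a constant $K_0$ such that $\OSC_{\gamma_{z,t},\,1/2+2\eta}(f)<K_0$ for all $z\in\R^d$ and $t>0$.
\end{lemma}

\begin{proof}
We use the following observation twice. If $\TV(\mu,\nu)\le\eta$ and both $\mu\{f\in J\}$ and $\nu\{f\in J'\}$ exceed $1/2+\eta$, then $J\cap J'\ne\varnothing$.

After a translation and a dilation we may consider $\gamma_{0,2}$. By \eqref{mix} this is the law of $G+RU$ with $G,R,U$ independent. Let $b=(7/\eta)^{1/2}$ and
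\[
\mathcal R=\{r\ge\sqrt d/b:\ |r-\sqrt d|\le b\}.
\]
This is an interval of length at most $2b$, and $\PP\{R\in\mathcal R\}\ge1-\eta$ by \eqref{R}.

Fix $r\in\mathcal R$. For each $x$ choose an interval $J_x$ of length at most $1$ with $\mu_{B(x,r)}\{f\in J_x\}>\alpha$, and a point $m(x)\in J_x$. By \eqref{shift} and the observation, $|m(x)-m(y)|\le2$ when $|x-y|\le\eta/b$. Hence, with $b_1=2b/\eta$,
\[
|m(x)-m(y)|\le2+b_1|x-y|,\qquad x,y\in\R^d.
\]
The function $\tilde m(x)=\inf_y(m(y)+b_1|x-y|)$ is therefore $b_1$-Lipschitz and satisfies $|\tilde m-m|\le2$. By \eqref{conc}, the variable $\tilde m(G)$ lies within $b_1/\sqrt\eta$ of its mean with probability at least $1-\eta$. Let $\nu_r$ be the law of $G+rU$. Conditioning on $G$, we find an interval $J(r)$ of length $6+2b_1/\sqrt\eta$ such that
\begin{equation}\label{nur}
\nu_r\{f\in J(r)\}\ge\alpha(1-\eta)>1/2+3\eta.
\end{equation}

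Now let $r$ vary. The measures $\nu_r$ are rotation invariant, so their distances in total variation equal those of the laws of $|G+rU|$. Given $|U|=s\le1$, this variable has the law of $|G+rse_1|$. Thus
\[
\TV(\nu_r,\nu_{r'})\le\sup_{0\le s\le1}\TV(\gamma_{rse_1,1},\gamma_{r'se_1,1})\le|r-r'|.
\]
By the observation, $J(r)$ meets $J(r')$ whenever $r,r'\in\mathcal R$ and $|r-r'|\le\eta$. So all the intervals $J(r)$, $r\in\mathcal R$, lie in one interval $J$ of bounded length. Integrating \eqref{nur}, we get
\[
\gamma_{0,2}\{f\in J\}\ge(1/2+3\eta)(1-\eta)>1/2+2\eta.\qedhere
\]
\end{proof}

The following is a Gaussian counterpart of \cite[Proposition 5.1]{Kar}. The covering argument is replaced by a Brownian stopping time, a classical device for martingale $\BMO$ (see \cite{GS}, and \cite{SZ} for a related use of Brownian motion).

\begin{proposition}\label{P}
Let $K_1=K_0/\eta$ and $\gamma=\gamma_{z,t}$. If $\gamma\{f>\lambda\}\le1/2$, then
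\[
\gamma\{f>\lambda+K_1\}\le\tfrac12\,\gamma\{f>\lambda\}.
\]
\end{proposition}

\begin{proof}
Put $g=\min\{1,(f-\lambda)_+/K_1\}$ and let $W$ be a Brownian motion started at $z$. The martingale $M_s=\int g\,d\gamma_{W_s,t-s}$, $0\le s<t$, is continuous and converges a.s.\ to $g(W_t)$. Also $M_0\le1/2$. Let $\tau$ be the first time it equals $1/2$, with $\tau=t$ if there is none. Then $\tau<t$ a.s.\ on the event $\{g(W_t)=1\}$.

On $\{\tau<t\}$ the conditional law of $W_t$ given the past up to $\tau$ is $\gamma'=\gamma_{W_\tau,t-\tau}$, and $\int g\,d\gamma'=1/2$. Lemma \ref{L3} gives an interval $J\subset[0,1]$ of length at most $\eta$ with $\gamma'\{g\in J\}>1/2+2\eta$. If $0\in J$, then $\int g\,d\gamma'\le\eta+1/2-2\eta<1/2$, which is impossible. In the same way $1\notin J$. Hence $\gamma'\{g=1\}<1/2<\gamma'\{0<g<1\}$. Taking expectations over $\{\tau<t\}$, we obtain $\gamma\{g=1\}\le\gamma\{0<g<1\}$. Thus $\gamma\{g=1\}\le\frac12\gamma\{g>0\}$, and the claim follows.
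\end{proof}

Iterate Proposition \ref{P} for $f$ and for $-f$, starting from a median. This shows that $u$ is well defined and
\begin{equation}\label{GJN}
\|f(z+\sqrt t\,G)-u(z,t)\|_{\exp}\lesssim1,\qquad z\in\R^d,\ t>0.
\end{equation}
For a unit vector $e$ we have $\partial_eu(z,t)=t^{-1/2}\,\E\big[(f(z+\sqrt t\,G)-u(z,t))\,G\cdot e\big]$. So by \eqref{GJN} and the Cauchy--Schwarz inequality,
\begin{equation}\label{Lip}
|u(z,t)-u(z',t)|\lesssim|z-z'|/\sqrt t.
\end{equation}

From now on $B_0=B(0,\sqrt d)$. The next lemma reduces the study of $f$ on $B_0$ to that of $u(\cdot,1/d)$ on a sphere.

\begin{lemma}\label{L4}
There are random vectors $X$, uniform in $B_0$, and $Z^*$, uniform on the sphere $\{|z|=\sqrt{d-1}\}$, such that $\|f(X)-u(Z^*,1/d)\|_{\exp}\lesssim1$.
\end{lemma}

\begin{proof}
Let $Z=X+G/\sqrt d$ with $G$ independent of $X$, and put $Z^*=\sqrt{d-1}\,Z/|Z|$. By the symmetry of the Gaussian kernel and \eqref{GJN},
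\begin{align*}
\PP\{|f(X)-u(Z,1/d)|>\lambda\}&=\frac1{|B_0|}\int\gamma_{z,1/d}\big(B_0\cap\{|f-u(z,1/d)|>\lambda\}\big)dz\\
&\lesssim\frac{e^{-c\lambda}}{|B_0|}\int\gamma_{z,1/d}(B_0)^{1/2}dz.
\end{align*}
If $|z|=\sqrt d(1+y/d)$ with $y>0$, then $B_0$ lies in a half-space at distance $y/\sqrt d$ from $z$, so $\gamma_{z,1/d}(B_0)\le e^{-y^2/2}$. In polar coordinates,
\[
\frac1{|B_0|}\int\gamma_{z,1/d}(B_0)^{1/2}dz\le1+\int_0^\infty(1+y/d)^{d-1}e^{-y^2/4}dy\lesssim1.
\]
Thus $\|f(X)-u(Z,1/d)\|_{\exp}\lesssim1$. Next, by \eqref{Lip},
\begin{align*}
|u(Z,1/d)-u(Z^*,1/d)|&\lesssim\big||Z|^2-(d-1)\big|\\
&\le1+(d-|X|^2)+\frac{2|X\cdot G|}{\sqrt d}+\frac{|G|^2}d.
\end{align*}
Each term has bounded norm $\|\cdot\|_{\exp}$. For the second this is \eqref{V}, and for the third we condition on $X$.
\end{proof}

\section{Proof of Theorem \ref{T2}: the upper bound}\label{S4}

In this section $\|f\|_{\BMO^p}\le1$. By \eqref{cheb}, the results of Section \ref{S3} apply to $f/9$ with $\alpha=3/4$. We first estimate the cost of flattening a Gaussian kernel in one direction.

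\begin{lemma}\label{L5}
For every $\varepsilon>0$ there are $C_0$ and $d_0$, depending only on $p$ and $\varepsilon$, with the following property. Let $d\ge d_0$, let $e$ be a unit vector, and let $G'$ be a standard Gaussian vector in $e^\perp$, independent of $N$. Then for all $z\in\R^d$, $t>0$ and $0<w\le1$,
\[
\Big|\E f\big(z+\sqrt t(wNe+G')\big)-u(z,t)\Big|\le\frac{1+\varepsilon}{\sigma_p}\log\frac1w+C_0.
\]
\end{lemma}

\begin{proof}
We may assume $z=0$, $t=1$, $e=e_1$. Let $p'$ be the exponent conjugate to $p$. By \eqref{sigma} and duality there are $a\in\R$ and a bounded Lipschitz function $k$ with $\|k(N)\|_{L^{p'}}\le1$ such that $k_0=k-\E k(N)$ satisfies
\[
I:=\E\big[k_0(N)\log|N+a|\big]\ge\sigma_p/\sqrt{1+\varepsilon}.
\]
They depend only on $p$ and $\varepsilon$.

We claim that for large $d$ and all $x\in\R^d$, $v>0$,
\begin{equation}\label{atom}
\big|\E[f(x+vG)k_0(\pm G_1)]\big|\le\sqrt{1+\varepsilon}.
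\end{equation}
By reflection it suffices to treat the plus sign. Write $G=RU$ as in \eqref{mix} and put $\xi=f(x+vG)$. The expectation in \eqref{atom} equals $\E[(\xi-\E\xi)k(G_1)]$. Since $G_1-Y=(R-\sqrt d)U_1$, we have $\E(G_1-Y)^2\le6/d$. So by \eqref{GJN}, replacing $k(G_1)$ with $k(Y)$ causes an error $O(d^{-1/2})$. Given $R$, the point $x+vG$ is uniform in $B(x,vR)$, and $Y$ is independent of $R$. Therefore
\[
\big|\E[(\xi-\E\xi)k(Y)]\big|=\big|\E[(\xi-f_{B(x,vR)})k(Y)]\big|\le\|k(Y)\|_{L^{p'}}\le1+o(1).
\]
This proves \eqref{atom}.

Put $g(y)=\E f(ye_1+G')$ and $m(v)=\E g(vN)$. By \eqref{GJN}, $g\in L^2(\phi\,dy)$. Our task is to estimate $|m(w)-m(1)|$. For $0<v\le1$ let $x_v=\sqrt{1-v^2}\,G'$, with $G'$ independent of $G$. Then $x_v+vG$ has first coordinate $vG_1$, and its other coordinates form an independent standard Gaussian vector. This has two consequences. First,
\[
g(vG_1)-m(v)=\E\big[f(x_v+vG)-u(x_v,v^2)\,\big|\,G_1\big],
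\]
so that \eqref{GJN} yields
\begin{equation}\label{gL2}
\int|g(vy)-m(v)|^2\phi(y)dy\lesssim1.
\end{equation}
Second, averaging \eqref{atom} over $x=x_v\pm vae_1$ gives $|\E[g(\pm v(N+a))k_0(N)]|\le\sqrt{1+\varepsilon}$. Consequently
\begin{equation}\label{gk}
\left|\int g(vy)\kappa(y)dy\right|\le\sqrt{1+\varepsilon},\qquad\text{where}\quad\kappa(y)=\frac12\sum_\pm(k_0\phi)(\pm y-a).
\end{equation}

The kernel $\kappa$ is even, has integral zero and satisfies $|\kappa(y)|\lesssim e^{-y^2/3}$. Its logarithmic moment is $\int\kappa(y)\log|y|\,dy=I$. Define
\[
\Phi(y)=\frac1{|y|}\int_{|y|}^\infty\kappa=-\frac1{|y|}\int_0^{|y|}\kappa.
\]
The two formulas show that $|\Phi(y)|\lesssim e^{-y^2/3}$, and integration by parts gives $\int\Phi=I$. Moreover $\partial_v\big(v^{-1}\Phi(y/v)\big)=v^{-2}\kappa(y/v)$. Hence by Fubini's theorem and \eqref{gk},
\[
\left|\int\big(g(y)-g(wy)\big)\Phi(y)dy\right|=\left|\int_w^1\int g(vy)\kappa(y)dy\,\frac{dv}v\right|\le\sqrt{1+\varepsilon}\,\log\frac1w.
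\]
Since $\int\Phi^2/\phi\lesssim1$, inequality \eqref{gL2} implies $\big|\int g(vy)\Phi(y)dy-I\,m(v)\big|\lesssim1$. Using this for $v=w$ and $v=1$, we get
\[
I\,|m(w)-m(1)|\le\sqrt{1+\varepsilon}\,\log(1/w)+C.
\]
It remains to divide by $I$.
\end{proof}

\begin{proof}[Proof of \eqref{upper}]
We may take $B=B_0$. We shall reach the sphere of Lemma \ref{L4} by a random walk whose steps are orthogonal to its current position.

Put $\varepsilon=(\theta-1)/4$ and $M_0=\max\{1,\sigma_pC_0/\varepsilon\}$. For large $d$ choose an integer $n\ge1$ and $M\in[M_0,2M_0]$ with $2nM=\log(d/2)$. Set
\[
t_j=\tfrac12e^{-2jM},\qquad\rho_j=\sqrt{d(1-t_j)},\qquad0\le j\le n.
\]
Then $t_n=1/d$ and $\rho_n=\sqrt{d-1}$. Let $G,G^{(0)},\dots,G^{(n-1)}$ be independent standard Gaussian vectors. Put $Z_0=\rho_0G/|G|$. Given $Z_j$, let $H_j$ be the orthogonal projection of $G^{(j)}$ onto $Z_j^\perp$, and define
\[
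Z_j'=Z_j+\sqrt{t_j-t_{j+1}}\,H_j,\qquad Z_{j+1}=\rho_{j+1}Z_j'/|Z_j'|.
\]
The construction commutes with rotations. So $Z_n$ has the same law as the vector $Z^*$ of Lemma \ref{L4}.

Let $\E_j$ denote the conditional expectation given $G,G^{(0)},\dots,G^{(j-1)}$. We split
\[
u(Z_{j+1},t_{j+1})-u(Z_j,t_j)=D_j+\Delta_j+r_j,
\]
where
\begin{align*}
D_j&=\E_ju(Z_j',t_{j+1})-u(Z_j,t_j),\\
\Delta_j&=u(Z_j',t_{j+1})-\E_ju(Z_j',t_{j+1}),\\
r_j&=u(Z_{j+1},t_{j+1})-u(Z_j',t_{j+1}).
\end{align*}

The quantity $\E_ju(Z_j',t_{j+1})$ is the mean of $f$ against a Gaussian measure centered at $Z_j$. Its variance is $t_{j+1}$ in the direction of $Z_j$ and $t_j$ in the orthogonal directions. Lemma \ref{L5} with $w=e^{-M}$ gives $|D_j|\le(1+2\varepsilon)M/\sigma_p$. Thus $D=\sum_jD_j$ satisfies
\begin{equation}\label{D}
|D|\le(1+2\varepsilon)L/2.
\end{equation}

By \eqref{Lip}, $u(Z_j',t_{j+1})$ is a $Ce^M$-Lipschitz function of $G^{(j)}$, and $M\lesssim1$. Successive applications of \eqref{conc} show that $\Delta=\sum_j\Delta_j$ satisfies $\E e^{\beta\Delta}\le e^{C\beta^2n}$ for all real $\beta$. Hence
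\begin{equation}\label{Delta}
\E\Delta=0,\qquad\PP\{|\Delta|>y\}\le2\exp(-cy^2/\log d),\quad y>0.
\end{equation}

By orthogonality, $|Z_j'|^2-\rho_{j+1}^2=(t_j-t_{j+1})(|H_j|^2-d)$. Since $\rho_{j+1}\ge\sqrt{d/2}$, inequality \eqref{Lip} gives
\[
|r_j|\lesssim\frac{t_j}{\sqrt{t_{j+1}}}\cdot\frac{\big||H_j|^2-d\big|}{\sqrt d}.
\]
Here $|H_j|$ is distributed as the length of a standard Gaussian vector in $\R^{d-1}$. So $\|r_j\|_{\exp}\lesssim e^M\sqrt{t_j}\lesssim e^{-j}$.

For the initial point we have $|u(Z_0,1/2)-u(G/\sqrt2,1/2)|\lesssim\big||G|-\sqrt d\big|$. The variable $u(G/\sqrt2,1/2)$ is a $C$-Lipschitz function of $G$ with mean $u(0,1)$. Therefore $\|u(Z_0,t_0)-u(0,1)\|_{\exp}\lesssim1$. Summing up,
\begin{equation}\label{sum}
u(Z_n,1/d)-u(0,1)=D+\Delta+r,\qquad\|r\|_{\exp}\lesssim1.
\end{equation}

Taking expectations in \eqref{sum} and in Lemma \ref{L4}, we find
\[
|f_{B_0}-u(0,1)|\le(1+2\varepsilon)L/2+C.
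\]
Combining this with Lemma \ref{L4} and \eqref{D}--\eqref{sum}, we obtain for $y>0$
\[
\mu_{B_0}\{|f-f_{B_0}|>(1+2\varepsilon)L+C+3y\}\le2e^{-cy^2/\log d}+4e^{-cy}.
\]
If $\lambda\ge\theta L=(1+4\varepsilon)L$ and $d$ is large, then $y=(\lambda-(1+2\varepsilon)L-C)/3$ satisfies $y\gtrsim\lambda\gtrsim\log d$. So the right side is at most $6e^{-c\lambda}$. For large $d$ the factor $6$ is absorbed by decreasing $c$.
\end{proof}

The lower bounds in Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S6}, whose constructions use only Section \ref{S2}.

\section{Proofs of Theorems \ref{T1}, \ref{T3} and \ref{T4}}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that \eqref{JN} holds and let $0<\theta<1$. Then \eqref{lower} gives $c(\theta L)^{-p}\le Ae^{-\theta L/K}$ for large $d$. Hence $K\ge(\theta-o(1))L/(p\log L)$.

Conversely, let $\theta>1$ and $K=\theta L/(p\log(\theta L))$. Note that $K\to\infty$. We check that $T_{d,p}(\lambda)\le Ae^{-\lambda/K}$ for large $d$. For $\lambda\le1$ the right side is at least $1$. For $\lambda\ge\theta L$ we use \eqref{upper}. The concave function $\log A+p\log\lambda-\lambda/K$ is non-negative at $\lambda=1$ and at $\lambda=\theta L$. So between these points $T_{d,p}(\lambda)\le\lambda^{-p}\le Ae^{-\lambda/K}$.

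Since $\log L=\log\log d+O(1)$, the theorem follows by letting $\theta\to1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
By the classical John--Nirenberg theorem it suffices to consider large $d$. If $\|f\|_{\BMO^p}\le1$, split the integral at the level $2L$ and apply \eqref{upper}. This gives $\int|f-f_B|^qd\mu_B\le(2L)^{q-p}+C$. In the other direction, the $q$th power of the supremum is at least $(L/2)^qT_{d,p}(L/2)\gtrsim L^{q-p}$ by \eqref{lower}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{T3}]
Let $\|f\|_{\BMO_\alpha}<1$. By Stirling's formula $|B_0|(2\pi e)^{-d/2}\sim d^{-1/2}$, and so $\mu_{B_0}\le C\sqrt d\,\gamma_{0,1}$. Then \eqref{GJN} gives $\int e^{c|f-u(0,1)|}d\mu_{B_0}\lesssim\sqrt d$. By Jensen's inequality
\[
\int|f-f_{B_0}|d\mu_{B_0}\le2\int|f-u(0,1)|d\mu_{B_0}\lesssim\log d.
\]
Every ball is reduced to $B_0$ by a translation and a dilation.
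\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $\|f\|_{\BLO_\alpha}<1$, so that Section \ref{S3} applies. We first show that
\begin{equation}\label{inf}
u(z,t)\le\INF_{B(z,\sqrt{dt})}(f)+C.
\end{equation}
Denote the infimum on the right by $m$. If $r\ge\sqrt{dt}$, then $\INF_{B(z,r)}(f)\le m$, and so $\mu_{B(z,r)}\{f\le m+1\}>1/2$. By \eqref{mix} and \eqref{R} we get $\gamma_{z,t}\{f\le m+1\}\ge c$. Together with \eqref{GJN} this proves \eqref{inf}.

Take $X$ and $Z^*$ from Lemma \ref{L4}. Let $X'=Z^*+\zeta Z^*/|Z^*|$, where $\zeta$ is independent of them and uniform on $[-1/2,1/2]$. We claim that the law of $X'$ is at most $C\gamma_{0,1}$. Both measures are rotation invariant, so it suffices to bound the density of $|G|$ from below on the interval $|r-\sqrt{d-1}|\le1/2$. This density attains its maximum at $\sqrt{d-1}$. The maximum is at least $c$, because $|G|$ has variance at most $1$. On the interval, the second derivative of the logarithm of the density is $-1-(d-1)/r^2\ge-5$. The claim follows.

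Thus $\|f(X')-u(0,1)\|_{\exp}\lesssim1$ by \eqref{GJN}. Almost surely $X'$ is a Lebesgue point of $f$ lying in $B(Z^*,1)$, so \eqref{inf} gives $u(Z^*,1/d)\le f(X')+C$. It also gives $u(0,1)\le\INF_{B_0}(f)+C$. Hence a.s.
\[
0\le f(X)-\INF_{B_0}(f)\le|f(X)-u(Z^*,1/d)|+|f(X')-u(0,1)|+C.
\]
The right side has bounded norm $\|\cdot\|_{\exp}$. This proves the exponential estimate for $B_0$, and hence for every ball. Integrating it and using \eqref{cheb}, we obtain the equivalence of the norms.
\end{proof}

\section{Examples}\label{S6}

\subsection{A logarithm localized near the equator}
Fix $0<\eta<1/12$, let $d$ be large, and let
\begin{equation}\label{par}
d^{-\eta}\le\delta\le1,\qquad0<\ell\le(1/2-6\eta)\log d.
\end{equation}
Define
\begin{align*}
&\Psi(y)=\min\big\{\ell,\log_+\big(d^{1/2-4\eta}/|y|\big)\big\},\qquad\psi(x)=\Psi(|x|^2-d),\\
&h(x)=\min\{1,(2-|x_1|/\delta)_+\}.
\end{align*}
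The function $\Psi$ equals $\ell$ for $|y|\le d^{2\eta}$, vanishes for $|y|\ge d^{1/2-4\eta}$, and is $d^{-2\eta}$-Lipschitz. Our examples are
\[
f_1=(2h-1)\psi,\qquad f_2=h\psi.
\]
The point is that $\psi=\ell$ on almost all of $B_0$, while $\psi=0$ on almost all of every ball of intermediate size. Those are the only balls on which the oscillation of $h$ would be harmful.

A dimension-free bound for $\|\psi\|_{\BMO}$ follows from the estimate of Nazarov, Sodin and Volberg \cite{NSV} for logarithms of polynomials. We argue directly because we need the exact constant. Call an event \emph{negligible} if its probability is at most $Cd^{-\eta}$. All terms $o(1)$ below refer to $d\to\infty$ and are uniform in $\delta$, $\ell$ and the ball.

\begin{lemma}\label{L6}
Let $X=z+s\sqrt d\,U$ be uniform in $B(z,s\sqrt d)$.
\begin{enumerate}
\item[(a)] If $s\ge1/2$, then $\PP\{h(X)\ne0\}\le8\delta$.
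\item[(b)] If $s\le d^{-3\eta}$, the event $|h(X)-h(z)|>d^{-\eta}$ is negligible.
\item[(c)] If $s\le2$, there are $a\in\R$, a monotone $1$-Lipschitz function $S:\R\to[0,\ell]$ and a copy $Y'$ of $Y$ such that the event $|\psi(X)-S(\log|Y'+a|)|>d^{-\eta}$ is negligible.
\item[(d)] If $s\ge2$ or $d^{-3\eta}\le s\le1/2$, the event $\psi(X)\ne0$ is negligible.
\item[(e)] We have $\mu_{B_0}\{h=1,\,\psi=\ell\}\ge\delta/4$ and $\mu_{B_0}\{h=0,\,\psi=\ell\}\ge1-5\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The density of $X_1=z_1+sY$ is at most $1/s$. Hence $\PP\{h(X)\ne0\}\le4\delta/s$, which gives (a). In case (b) we have $\E|h(X)-h(z)|\le s/\delta\le d^{-2\eta}$, and Chebyshev's inequality applies.

Let $e$ be a unit vector with $z=|z|e$ and put $Y'=\sqrt d\,U\cdot e$. Then
\begin{equation}\label{rad}
|X|^2-d=a_0+bY'-s^2V,\qquad a_0=|z|^2+(s^2-1)d,\quad b=2s|z|.
\end{equation}
If $s\le2$, then $\E|\psi(X)-\Psi(a_0+bY')|\le8d^{-2\eta}$ by \eqref{V}. This proves (c), with $a=a_0/b$ and $S(v)=\Psi(be^v)$ if $b>0$, and with a constant $S$ if $b=0$.

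We turn to (d). The support of $\psi$ lies in $B(0,\sqrt{2d})$, so for $s\ge2$ the probability is at most $2^{-d/2}$. Let $d^{-3\eta}\le s\le1/2$. If $|z|\le\sqrt d/4$, then $|X|\le3\sqrt d/4$ and $\psi(X)=0$. Otherwise $b\ge d^{1/2-3\eta}/2$, and \eqref{rad} gives
\[
\PP\{\psi(X)\ne0\}\le\PP\{V>d^{1/2-4\eta}\}+\PP\{|a_0+bY'|\le2d^{1/2-4\eta}\}\le10d^{-\eta}.
\]

Finally, $\mu_{B_0}\{\psi\ne\ell\}\le\PP\{V>d^{2\eta}\}\le\delta/10$ for large $d$. Also $\mu_{B_0}\{h\ne0\}\le4\delta$ and $\mu_{B_0}\{h=1\}\ge2\delta\phi_d(1)\ge2\delta/5$, because $\phi(1)>1/5$. This proves (e).
\end{proof}

\begin{lemma}\label{L7}
Let $X$ be as in Lemma \ref{L6}. If $s\le1/2$, then $\osc_p(f_i(X))\le\sigma_p+o(1)$ for $i=1,2$. Moreover,
\begin{equation}\label{f1}
\|f_1\|_{\BMO^p}\le\sigma_p+4\ell(8\delta)^{1/p}+o(1).
\end{equation}
\end{lemma}

\begin{proof}
All functions involved are bounded by $\log d$, so a negligible event contributes $o(1)$ to their $L^p$ norms. Parts (c) and (d) of Lemma \ref{L6}, with Lemmas \ref{L1} and \ref{L2}, give
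\[
\osc_p(\psi(X))\le\sigma_p+o(1)\quad\text{for every ball}.
\]
If $s\le d^{-3\eta}$, then by (b) the variable $f_i(X)$ differs from $b_i\psi(X)$ by $o(1)$ in $L^p$, where $b_i\in[-1,1]$ is a constant. If $d^{-3\eta}\le s\le1/2$, then $f_i(X)$ is $o(1)$ in $L^p$ by (d). This proves the first claim. If $s\ge1/2$, then by (a)
\[
\osc_p(f_1(X))\le\osc_p(\psi(X))+4\|h(X)\psi(X)\|_{L^p}\le\sigma_p+4\ell(8\delta)^{1/p}+o(1).\qedhere
\]
\end{proof}

\subsection{The lower bounds}

\begin{proof}[Proof of \eqref{lower}]
Choose $\varepsilon>0$ and $0<\eta<1/12$ with $\theta(1+\varepsilon)^3\le1-12\eta$. Given $1\le\lambda\le\theta L$, put
\[
\ell=(1+\varepsilon)^3\sigma_p\lambda/2,\qquad\delta=c_0\lambda^{-p}.
\]
Here $c_0>0$ depends only on $p$ and $\varepsilon$, and is so small that $4\ell(8\delta)^{1/p}\le\varepsilon\sigma_p/2$ and $1-5\delta\ge(1+\varepsilon)^{-1}$. For large $d$ the conditions \eqref{par} hold, and $\|f_1\|_{\BMO^p}\le(1+\varepsilon)\sigma_p$ by \eqref{f1}.

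By Lemma \ref{L6}(e) we have $(f_1)_{B_0}\le-\ell+10\delta\ell$, while $f_1=\ell$ on a set of $\mu_{B_0}$-measure at least $\delta/4$. On that set
\[
\frac{f_1-(f_1)_{B_0}}{(1+\varepsilon)\sigma_p}\ge\frac{2\ell(1-5\delta)}{(1+\varepsilon)\sigma_p}\ge(1+\varepsilon)\lambda.
\]
Hence $T_{d,p}(\lambda)\ge c_0\lambda^{-p}/4$. Theorem \ref{T2} is now proved in full.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{T3}]
By \eqref{cheb} we may assume that $d$ is large. Take $\eta=1/20$, $\ell=\frac15\log d$ and $\delta=(1-\alpha)/16$. On balls with $s\ge1/2$ the $\alpha$-oscillation of $f_2$ is zero by Lemma \ref{L6}(a). On the other balls it is bounded, by Lemma \ref{L7} and Chebyshev's inequality. So $\|f_2\|_{\BMO_\alpha}\lesssim1$. By Lemma \ref{L6}(e), the function $f_2$ takes each of the values $0$ and $\ell$ on a set of $\mu_{B_0}$-measure at least $\delta/4$. Therefore $\|f_2\|_{\BMO}\ge\delta\ell/4\gtrsim\log d$.
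\end{proof}

\subsection{Muckenhoupt weights}
Let $[w]_{A_2}=\sup_Bw_B\cdot(w^{-1})_B$, the supremum being over balls. We show that a bound on $[w]_{A_2}$ does not imply a reverse H\"older inequality whose exponent and constant are both independent of $d$.

\begin{corollary}\label{C2}
There is an absolute constant $C$ such that for every large $d$ some weight $w$ on $\R^d$ satisfies
\[
[w]_{A_2}\le C,\qquad w_{B_0}\le5,\qquad(w^{1+\varepsilon})_{B_0}\ge\tfrac14d^{\varepsilon/20}\quad\text{for all }\varepsilon>0.
\]
\end{corollary}

\begin{proof}
Take $\eta=1/20$, $\ell=\frac15\log d$, $\delta=d^{-\eta}$ and $w=e^{f_2/4}$. Then $1\le w\le e^{\ell/4}=d^\eta$. The two estimates on $B_0$ follow from $\mu_{B_0}\{h\ne0\}\le4\delta$ and Lemma \ref{L6}(e).

To bound $[w]_{A_2}$ it suffices to find, for each ball, a number $m\in[0,\ell]$ with $\E e^{|f_2(X)-m|/4}\lesssim1$. A negligible event contributes $O(1)$ to this expectation. If $s\ge d^{-3\eta}$, then $f_2(X)=0$ outside a negligible event by Lemma \ref{L6}(a),(d), and we take $m=0$. If $s<d^{-3\eta}$, we take $m=h(z)S(\log(1+|a|))$, with $S$ and $a$ from Lemma \ref{L6}(c). By parts (b) and (c), outside a negligible event
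\[
|f_2(X)-m|\le|\Lambda_a(Y')|+(1+\ell)d^{-\eta}.
\]
The required bound now follows from \eqref{log}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGMN} F.~Barthe, O.~Gu\'edon, S.~Mendelson and A.~Naor, \emph{A probabilistic approach to the geometry of the $\ell_p^n$-ball}, Ann. Probab. \textbf{33} (2005), 480--513.

\bibitem{CR} R.~R.~Coifman and R.~Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. \textbf{79} (1980), 249--254.

\bibitem{Cw} M.~Cwikel, \emph{Unions of cubes in $\R^n$, combinatorics in $\mathbb Z^n$ and the John--Nirenberg and John--Str\"omberg inequalities}, arXiv:1702.00602.

\bibitem{CSS} M.~Cwikel, Y.~Sagher and P.~Shvartsman, \emph{A new look at the John--Nirenberg and John--Str\"omberg theorems for BMO. Lecture notes}, arXiv:1011.0766.

\bibitem{DG} G.~Dafni and R.~Gibara, \emph{BMO on shapes and sharp constants}, arXiv:1905.00144.

\bibitem{GS} R.~K.~Getoor and M.~J.~Sharpe, \emph{Conformal martingales}, Invent. Math. \textbf{16} (1972), 271--308.

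\bibitem{John} F.~John, \emph{Quasi-isometric mappings}, Seminari 1962/63 Anal. Alg. Geom. e Topol., vol.~2, Ist. Naz. Alta Mat., Rome, 1965, 462--473.

\bibitem{JN} F.~John and L.~Nirenberg, \emph{On functions of bounded mean oscillation}, Comm. Pure Appl. Math. \textbf{14} (1961), 415--426.

\bibitem{Kar} G.~A.~Karagulyan, \emph{Maximal operators on spaces BMO and BLO}, arXiv preprint, February 2025.

\bibitem{Kor} A.~A.~Korenovskii, \emph{On the connection between mean oscillation and exact integrability classes of functions}, Mat. Sb. \textbf{181} (1990), 1721--1727.

\bibitem{Led} M.~Ledoux, \emph{The concentration of measure phenomenon}, Amer. Math. Soc., Providence, RI, 2001.

\bibitem{Ler} A.~K.~Lerner, \emph{The John--Nirenberg inequality with sharp constants}, arXiv:1303.3310.

\bibitem{NSV} F.~Nazarov, M.~Sodin and A.~Volberg, \emph{The geometric Kannan--Lov\'asz--Simonovits lemma, dimension-free estimates for the distribution of the values of polynomials, and the distribution of the zeros of random analytic functions}, St. Petersburg Math. J. \textbf{14} (2003), 351--366.

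\bibitem{SS} M.~Shaked and J.~G.~Shanthikumar, \emph{Stochastic orders}, Springer, New York, 2007.

\bibitem{SZ} L.~Slavin and P.~Zatitskii, \emph{Dimension-free estimates for semigroup BMO and $A_p$}, arXiv:1908.02602.

\bibitem{Str} J.-O.~Str\"omberg, \emph{Bounded mean oscillation with Orlicz norms and duality of Hardy spaces}, Indiana Univ. Math. J. \textbf{28} (1979), 511--544.

\bibitem{WZT} D.~Wang, J.~Zhou and Z.~Teng, \emph{Some characterizations of BLO space}, Math. Nachr. \textbf{291} (2018), 1908--1918.

\bibitem{Wik} I.~Wik, \emph{On John and Nirenberg's theorem}, Ark. Mat. \textbf{28} (1990), 193--200.

\bibitem{Zh} C.~Zhang, \emph{Sharp constants in the one-sided John--Nirenberg inequality for functions of bounded lower oscillation}, arXiv:2608.10892.

\end{thebibliography}

\end{document}
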